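\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sine}{\mathrm{Sine}_{\beta}}
\newcommand{\dist}{\mathrm{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\title{\bf Explicit Tridiagonal Matrices\\ with Random Matrix Local Statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we prove that the local eigenvalue statistics of random matrix theory hold for certain tridiagonal matrices which are given by a closed formula and contain no randomness. For the $n\times n$ symmetric matrix with $\sqrt{k}$ next to the diagonal and $2\cos(k\log^{4}k)$ on it, the empirical distribution of the normalized eigenvalue gaps converges to the GUE gap law. More generally, for every $\beta>0$ we give matrices whose spectrum, seen from a typical energy, converges to the $\Sine$ process.

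The proof rests on a stationary phase analysis of the transfer matrices and on the fact that the phases of the resonances, as functions of the energy, are asymptotically independent.
\end{abstract}

\section{Introduction}

The Gaussian ensembles have very simple tridiagonal forms. Trotter \cite{Tr} and Dumitriu and Edelman \cite{DE} showed that the matrix
\begin{equation}\label{model}
A_{n}=\begin{bmatrix}
d_{1}&b_{1}&&\\
b_{1}&d_{2}&\ddots&\\
&\ddots&\ddots&b_{n-1}\\
&&b_{n-1}&d_{n}
\end{bmatrix},
\end{equation}
with independent entries $d_{k}\sim N(0,2/\beta)$ and $b_{k}\sim\chi_{k\beta}/\sqrt{\beta}$, has the eigenvalues of the Gaussian $\beta$-ensemble. For $\beta=1,2,4$ this is the GOE, GUE and GSE. Valk\'o and Vir\'ag \cite{VV1} used this model to construct the local limit of the eigenvalues in the bulk, the $\Sine$ process. For $\beta=2$ it is the sine kernel process.

Popescu \cite{P} asked which features of the Gaussian model are really needed. He proved that for independent entries the semicircle law holds as soon as $b_{k}/\sqrt{k}\to1$ and $d_{k}$ stays bounded, both in the sense of moments, and he singled out dependent entries as the important case to understand. Local limits have since been obtained for other tridiagonal models with independent entries \cite{RRV,KVV}, and, at the edge, for the dependent entries which come from tridiagonalizing a Wigner matrix \cite{Kw}. Here we take the question to its extreme and ask whether any randomness is needed in the bulk.

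There is an older reason to ask this. Random matrix statistics are expected for single deterministic spectra, such as the zeros of the zeta function \cite{Mo} and the levels of chaotic systems \cite{BGS}. The theorems, however, concern ensembles. This is so for Wigner matrices \cite{EY}, for the families of curves of Katz and Sarnak \cite{KaS}, and for the matrices of Adhikari and Lemm \cite{AL}, which are generated by the doubling map from a random point. One can of course choose a typical random spectrum first and then fit a matrix to it. But we know of no sequence of matrices with entries given by a formula for which the GUE or GOE gap law has been proved. Even Poisson gaps were established for an explicit sequence only recently, by Lutsko and Technau \cite{LT}.

Our matrix model is \eqref{model} with
\begin{equation}\label{entries}
b_{k}=\sqrt{k},\qquad d_{k}=\sigma\cos\varphi(k),\qquad \sigma=\sqrt{8/\beta},
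\end{equation}
where, for instance, $\varphi(k)=k\log^{4}k$. It belongs to the class of \cite{P}, so the eigenvalues of $X_{n}=A_{n}/\sqrt{n}$ follow the semicircle law. We prove that their local statistics are those of $\Sine$. In particular, \emph{the diagonal $2\cos(k\log^{4}k)$ produces the GUE gap law, and the diagonal $2\sqrt2\cos(k\log^{4}k)$ produces the GOE gap law.}

To outline the idea, let us look at the first order of perturbation theory in $d_{k}$. Fix an energy $E\in(0,2)$ and write $x=k/n$. When $d_{k}=0$, the solutions of the eigenvalue equation oscillate for $x>E^{2}/4$ like $e^{\pm i\Theta(k)}$, where
\begin{equation}\label{theta}
\theta(x,E)=\arccos\frac{E}{2\sqrt{x}},\qquad \Theta(k)=\Theta(k,E)=-n\int_{E^{2}/4}^{k/n}\theta(x,E)\,dx .
\end{equation}
The diagonal reflects one of these waves into the other, with amplitude
\[
\sum_{k}\frac{d_{k}\,e^{-2i\Theta(k)}}{\sqrt{n(4x-E^{2})}} .
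\]
This sum comes from the \emph{resonances}, the points where $\varphi'(k)\equiv\pm2\theta$ modulo $2\pi$. Their number is of order $J=n\varphi''(n)$, which is about $4\log^{3}n$ in the example. Each contributes a term $\varrho e^{i\Psi}$ with $\varrho$ of order $J^{-1/2}$. In terms of the variable
\begin{equation}\label{u}
u=u(x,E)=\sqrt{\frac{4x-E^{2}}{4-E^{2}}},
\end{equation}
the resonances in an interval $dx$ have
\begin{equation}\label{var}
\sum\varrho^{2}\approx\frac{\sigma^{2}}{2}\,\frac{dx}{4x-E^{2}}=\frac{2}{\beta}\,\frac{du}{u}.
\end{equation}
When $E$ moves, the phases $\Psi$ turn with speeds $n\sqrt{4x-E^{2}}$. For different $x$ these are linearly independent functions of $E$, and there are only $n^{o(1)}$ of them. So the phases at a typical energy behave like independent uniform variables, and the partial sums behave like a complex Brownian motion with variance \eqref{var}. This is the noise which drives $\Sine$.

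Two things have to be added to turn this into a proof. All orders of the perturbation must be controlled. Also, the analysis breaks down near the turning point $x=E^{2}/4$, and we cannot appeal to independence to discard that part of the matrix.

The main result is Theorem~\ref{T1} in Section~\ref{s2}. There we dispose of the turning point by a spectral averaging identity, and reduce the theorem to a limit for transfer matrices, Proposition~\ref{P1}. In Section~\ref{s3} we write the transfer matrix as a product of small reflections, one for each resonance. Reductions of this kind are familiar from Stark--Wannier operators \cite{Pe,FL}. In Section~\ref{s4} we prove the independence of the phases and deduce Proposition~\ref{P1}. The role of the energy there is that of the angle in the central limit theorem of Salem and Zygmund \cite{SZ}, and, as in \cite{LT}, slow growth is what gives access to moments of all orders. Section~\ref{s5} contains an extension and some comments on the scope of the result.

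\section{Convergence of the Local Statistics}\label{s2}

Let $\varphi$ be a real function on $[1,\infty)$, smooth on $(1,\infty)$. We allow it to depend on $n$. Set $J=n\varphi''(n)$, and call $\varphi$ \emph{admissible} if, as $n\to\infty$,
\begin{equation}\label{adm}
\frac{J}{\log^{2}n}\to\infty,\qquad J=n^{o(1)},\qquad \frac{x\varphi''(nx)}{\varphi''(n)}\to1,
\end{equation}
where the last convergence holds with all derivatives in $x$, uniformly on compact subsets of $(0,\infty)$. The functions $t\log^{a}t$ with $a>3$ and $te^{\sqrt{\log t}}$ are admissible.

Let $E_{1}<\dots<E_{n}$ be the eigenvalues of $X_{n}$. For $E\in(-2,2)$ set
\[
\Xi_{n}(E)=\sum_{i=1}^{n}\delta_{n\sqrt{4-E^{2}}\,(E_{i}-E)} .
\]
We normalize $\Sine$ to have intensity $1/2\pi$, and we use the vague topology on point configurations.

\begin{theorem}\label{T1}
Let $\beta>0$, let $\varphi$ be admissible and let $A_{n}$ be given by \eqref{model} and \eqref{entries}. If $E$ is uniformly distributed on an interval $I\subset(-2,2)$, then $\Xi_{n}(E)$ converges in distribution to $\Sine$.
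\end{theorem}

The only random element here is the place from which we look at the spectrum. It disappears in the following consequence.

\begin{corollary}\label{C1}
Let $s_{i}=\frac{n}{2\pi}\sqrt{4-E_{i}^{2}}\,(E_{i+1}-E_{i})$. For any compact interval $I\subset(-2,2)$ and any $m\ge1$, the empirical distribution of $(s_{i},\dots,s_{i+m-1})$ over the indices with $E_{i}\in I$ converges weakly to the law of $m$ consecutive gaps of $\Sine$ under its Palm measure, scaled to have mean one.

In particular, for $d_{k}=2\cos(k\log^{4}k)$ and every $t\ge0$,
\[
\lim_{n\to\infty}\frac1n\#\{i<n:|E_{i}|<2,\ s_{i}\le t\}=\int_{0}^{t}\frac{d^{2}}{ds^{2}}\det(1-\mathcal{K}_{s})\,ds,
\]
where $\mathcal{K}_{s}$ is the operator on $L^{2}[0,s]$ with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$.
\end{corollary}

Before the proof we need some notation. In products of matrices the index increases from right to left. We write
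\[
D(t)=\begin{bmatrix}e^{it}&0\\0&e^{-it}\end{bmatrix},\qquad K(\zeta)=\begin{bmatrix}0&\zeta\\ \bar\zeta&0\end{bmatrix},\qquad T\cdot r=\frac{T_{11}r+T_{12}}{T_{21}r+T_{22}} .
\]
For $T\in SU(1,1)$ and $|r|=1$, the derivative of this map has modulus $|T'(r)|=|T_{21}r+T_{22}|^{-2}$, and $1-|T\cdot0|^{2}=|T_{22}|^{-2}$. Therefore
\begin{equation}\label{mob}
|T\cdot r-T\cdot0|=\big(1-|T\cdot0|^{2}\big)^{1/2}\,|T'(r)|^{1/2}.
\end{equation}

\paragraph{The limiting diffusion.} Fix $u_{0}\in(0,1)$. Let $Z$ be a complex Brownian motion on $[u_{0},1]$ with $d\langle Z,\bar Z\rangle=\frac{2}{\beta}\frac{du}{u}$ and $\langle Z,Z\rangle=0$, and let $\eta$ be an independent uniform angle. For $\lambda\in\R$ solve the It\^o equation
\begin{equation}\label{sde}
d\Pi_{\lambda}=K(e^{-i\lambda u}dZ)\,\Pi_{\lambda},\qquad \Pi_{\lambda}(u_{0})=\one,
\end{equation}
and set
\[
\rho_{u_{0}}(\lambda)=e^{i\eta+i\lambda}\,\big(\Pi_{\lambda}(1)\cdot0\big).
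\]
Put $v=\frac2\beta\log(u/u_{0})$. It\^o's formula gives $\det\Pi_{\lambda}=|\Pi_{11}|^{2}-|\Pi_{21}|^{2}=e^{-v}$. It also shows that $|\Pi_{11}|^{-1}$ has drift $\frac14|\Pi_{21}|^{2}|\Pi_{11}|^{-3}dv\le\frac14|\Pi_{11}|^{-1}dv$, so $\E|\Pi_{11}|^{-1}\le e^{v/4}$. Since $1-|\Pi_{\lambda}\cdot0|^{2}=e^{-v}|\Pi_{11}|^{-2}$, we obtain
\begin{equation}\label{trans}
\E\big[1-|\rho_{u_{0}}(\lambda)|^{2}\big]\le\E\big[(1-|\rho_{u_{0}}(\lambda)|^{2})^{1/2}\big]\le u_{0}^{1/(2\beta)}.
\end{equation}

We shall use the following standard diffusion approximation. It follows from the martingale functional central limit theorem and \cite[Theorem 5.4]{KP}.
\begin{itemize}
\item[(D)] Let $u_{0}<u_{*}\le1$. Consider a triangular array of independent rotation invariant variables $\zeta_{i}$, and increasing numbers $u_{i}$ within $o(1)$ of $[u_{0},u_{*}]$. Suppose that $\sum_{i}\E|\zeta_{i}|^{4}\to0$ and that $\sum_{i}\E|\zeta_{i}|^{2}\delta_{u_{i}}$ converges weakly to the measure $\frac{2}{\beta}\frac{du}{u}$ on $[u_{0},u_{*}]$. Then $\prod_{i}\big(\one+K(\zeta_{i}e^{-i\lambda u_{i}})\big)$ converges in distribution to $\Pi_{\lambda}(u_{*})$, jointly for finitely many $\lambda$.
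\end{itemize}

\paragraph{The transfer matrices.} Fix $x_{0}\in(0,1)$ and a compact interval $I\subset(0,2\sqrt{x_{0}})$, and put $k_{0}=\lfloor nx_{0}\rfloor$. For $z=\sqrt n\,E$ consider the equation
\begin{equation}\label{rec}
b_{k}\psi_{k+1}+d_{k}\psi_{k}+b_{k-1}\psi_{k-1}=z\psi_{k}.
\end{equation}
With $\theta_{k}=\theta(k/n,E)$, we encode a real solution by the complex numbers
\begin{equation}\label{W}
W_{k}=\Big(\frac{b_{k-1}}{\sin\theta_{k}}\Big)^{1/2}\big(e^{-i\theta_{k}}\psi_{k}-\psi_{k-1}\big),\qquad k/n>E^{2}/4 .
\end{equation}
For two solutions, $\Im(W_{k}\overline{W_{k}'})$ is their Wronskian, which is constant. Hence the matrix $T(E)$ which takes $(W_{k_{0}},\bar W_{k_{0}})$ to $(W_{n+1},\bar W_{n+1})$ lies in $SU(1,1)$. Finally set
\[
E_{\lambda}=E+\frac{\lambda}{n\sqrt{4-E^{2}}}.
\]
The next statement is proved in Sections~\ref{s3} and \ref{s4}.

\begin{proposition}\label{P1}
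Let $E$ be uniform on $I$. The finite dimensional distributions of $\lambda\mapsto T(E_{\lambda})\cdot0$ converge to those of $\rho_{u_{0}}$, where $u_{0}=u(x_{0},E)$ and $E$ is independent of the variables which drive \eqref{sde} and of $\eta$.
\end{proposition}

For the rest of this section $\psi$ is the solution with $\psi_{0}=0$ and $\psi_{1}=1$. Define
\[
r_{n}(\lambda)=\frac{W_{n+1}}{\bar W_{n+1}}(E_{\lambda})=T(E_{\lambda})\cdot\frac{W_{k_{0}}}{\bar W_{k_{0}}}(E_{\lambda}).
\]
The points of $\Xi_{n}(E)$ in a bounded set are the solutions of $r_{n}(\lambda)=1$. We know nothing about the initial phase $W_{k_{0}}/\bar W_{k_{0}}$, which is a function of the same variable $E$ as $T$. By \eqref{mob} and \eqref{trans} it will be forgotten, provided that $|T'|=|W_{k_{0}}|^{2}/|W_{n+1}|^{2}$ is not large at that point. This is true for any bounded diagonal.

\begin{lemma}\label{L1}
We have $\displaystyle\limsup_{n\to\infty}\frac{1}{|I|}\int_{I}\frac{|W_{k_{0}}|^{2}}{|W_{n+1}|^{2}}\,dE\le1$.
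\end{lemma}

\begin{proof}
Take a short interval $I'\subset I$. Let $W^{0}_{k_{0}}$ and $W^{0}_{n+1}$ be given by \eqref{W} with the angles frozen at $\vartheta=\theta(x_{0},E')$ and $\vartheta'=\theta(1,E')$, where $E'\in I'$ is fixed. On $I'$ this changes the moduli by factors $1+O(|I'|)+o(1)$.

We use the discrete form of Carmona's formula \cite{Ca}: for every polynomial $Q$ of degree at most $2n-2$,
\begin{equation}\label{carmona}
\frac1\pi\int_{\R}\frac{Q(z)}{|W^{0}_{n+1}(z)|^{2}}\,dz=\langle e_{1},Q(A_{n})e_{1}\rangle .
\end{equation}
To recall why this holds, put $\tilde A=A_{n}+b_{n}e^{-i\vartheta'}e_{n}e_{n}^{*}$ and $G=(\tilde A-z)^{-1}$. For real $z$ one has $\Im G_{11}=b_{n}\sin\vartheta'\,|G_{n1}|^{2}=|W^{0}_{n+1}|^{-2}$. The function $G_{11}$ is analytic in the upper half plane, and the first $2n-1$ coefficients of its expansion at infinity do not involve the corner entry.

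Let $F\ge0$ be a fixed polynomial, and take $Q(z)=F(z/\sqrt n)\,|W^{0}_{k_{0}}(z)|^{2}$. The polynomial $\psi_{k}$ satisfies $\psi_{k}(A_{n})e_{1}=e_{k}$. So, with $y=e^{-i\vartheta}e_{k_{0}}-e_{k_{0}-1}$,
\[
\int_{\R}F(E)\frac{|W^{0}_{k_{0}}|^{2}}{|W^{0}_{n+1}|^{2}}\,dE=\frac{\pi b_{k_{0}-1}}{\sqrt n\sin\vartheta}\langle y,F(X_{n})y\rangle .
\]
At a bounded distance from $k_{0}$ the entries of $X_{n}$ tend to $0$ on the diagonal and to $\sqrt{x_{0}}$ next to it. Therefore the right side converges to
\[
\frac{\sqrt{x_{0}}}{2\sin\vartheta}\int_{-\pi}^{\pi}F(2\sqrt{x_{0}}\cos t)\,|e^{-i\vartheta}-e^{it}|^{2}dt=\int_{-2\sqrt{x_{0}}}^{2\sqrt{x_{0}}}F(E)\,\frac{1-\cos\vartheta\cos t}{\sin\vartheta\sin t}\,dE,
\]
where $t=\theta(x_{0},E)$ in the last integral. The fraction there is $1+O(|I'|)$ on $I'$. Now take $F\ge1$ on $I'$, approximating the indicator of $I'$ boundedly on $[-2,2]$, and sum over a fine partition of $I$.
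\end{proof}

\paragraph{The circular ensemble.} We identify the limit by comparison with the circular $\beta$-ensemble, in the following form \cite{KN,KS}. Let $\alpha_{0},\alpha_{1},\dots$ be independent and rotation invariant, with $|\alpha_{k}|^{2}\sim\mathrm{Beta}(1,\beta(k+1)/2)$, and let $\eta$ be an independent uniform angle. Put
\[
B_{0}(z)=z,\qquad B_{k+1}(z)=z\,\frac{B_{k}(z)-\bar\alpha_{k}}{1-\alpha_{k}B_{k}(z)},\qquad r^{c}_{N}(\lambda)=e^{i\eta}B_{N-1}(e^{i\lambda/N}).
\]
Then $\Xi^{c}_{N}=\{\lambda:r^{c}_{N}(\lambda)=1\}$ is the set of angles of the circular $\beta$-ensemble with $N$ points, multiplied by $N$. It has intensity $1/2\pi$. It converges in distribution \cite{KS}, and the limit is $\Sine$ \cite{Na,VV2}.

Given a finite set of values of $\lambda$, let $\dist$ be the Wasserstein distance between the corresponding marginals of two processes, the cost being the average distance between coordinates. For a function $r$ with values in the unit circle and an interval $U$ with endpoints in $h\Z$, let $\mathcal{N}_{h}(U,r)$ be the number of cells $(jh,(j+1)h)\subset U$ such that
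\[
\arg r(jh)\in(-\pi/2,0)\quad\text{and}\quad\arg r((j+1)h)\in(0,\pi/2).
\]

\begin{lemma}\label{L2}
\begin{enumerate}
\item The finite dimensional distributions of $r^{c}_{N}$ converge to those of a process $r$ with uniform marginals, and $\dist(r,\rho_{u_{0}})\le u_{0}^{1/(4\beta)}$.
\item Let $U$ have dyadic endpoints, and let $h\to0$ through powers of $2$. Then
\[
\lim_{h\to0}\limsup_{N\to\infty}\E\big|\Xi^{c}_{N}(U)-\mathcal{N}_{h}(U,r^{c}_{N})\big|=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $z=e^{i\lambda/N}$. By rotation invariance, the variables $\pi_{k}=(1-|\alpha_{k}|^{2})/|1-\alpha_{k}B_{k}|^{2}$ are independent, and their laws do not depend on $\lambda$. They have mean $1$, and $\E\pi_{k}^{2}=\E\frac{1+|\alpha_{k}|^{2}}{1-|\alpha_{k}|^{2}}=1+O(1/k)$ for large $k$.

The sequence $z^{-k-1}B_{k}$ evolves under the matrices $\one+K(-\bar\alpha_{k}e^{-i\lambda(k+1)/N})$. Let $T$ be their product over $u_{0}N\le k\le N-2$, normalized to have determinant one. By (D), $e^{i\eta+i\lambda}(T\cdot0)$ converges to $\rho_{u_{0}}$. The modulus of $T'$ at the actual initial point is the product of the $\pi_{k}$ over the same range, and has mean $1$. Thus \eqref{mob}, \eqref{trans} and the Cauchy--Schwarz inequality give $\limsup_{N}\dist(r^{c}_{N},\rho_{u_{0}})\le u_{0}^{1/(4\beta)}$. As $u_{0}$ is arbitrary, the first part follows.

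The argument of $r^{c}_{N}$ increases in $\lambda$, with derivative $\frac1N\sum_{k=0}^{N-1}\pi_{k}\pi_{k+1}\cdots\pi_{N-2}$. The terms with $k<\varepsilon N$ have total mean $\varepsilon+o(1)$, and the sum of the others is bounded in $L^{2}$ for large $N$. So the derivatives are uniformly integrable. The same then holds for $\Delta/h$, where $\Delta$ is the increment of the argument over a cell. A cell with $\Delta<\pi/2$ is counted correctly by $\mathcal{N}_{h}$, almost surely. In any other cell the error is at most $1+\Delta/2\pi\le\Delta$. The total expected error is therefore at most $|U|\,\E[\Delta/h;\,\Delta\ge\pi/2]$, which tends to $0$ with $h$, uniformly in $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
Conjugating $-A_{n}$ by $\mathrm{diag}((-1)^{k})$ gives the matrix with phase $\varphi+\pi$, and $\Sine$ is symmetric under reflection. So it suffices to treat compact intervals $I\subset(0,2)$.

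Given $\kappa>0$, split $I$ into finitely many intervals, each with its own $x_{0}$, on which $E^{2}/4<x_{0}<1$ and $u(x_{0},E)\le\kappa$. Let $E$ be uniform on one of them. The map $E\mapsto E_{\lambda}$ tends to the identity in $C^{1}$, so Lemma~\ref{L1} applies at $E_{\lambda}$ as well. Together with \eqref{mob}, \eqref{trans} and Proposition~\ref{P1}, it gives
\[
\limsup_{n\to\infty}\E\big|r_{n}(\lambda)-T(E_{\lambda})\cdot0\big|\le\kappa^{1/(4\beta)}.
\]
By Proposition~\ref{P1} and Lemma~\ref{L2} we get $\limsup_{n}\dist(r_{n},r)\le2\kappa^{1/(4\beta)}$. The process $r_{n}$ does not depend on $x_{0}$, so the same bound holds for $E$ uniform on $I$. Letting $\kappa\to0$, we see that $r_{n}$ converges to $r$ in finite dimensional distributions.

It remains to pass to the points. If $r_{n}(\lambda)=e^{it}$, then by \eqref{W}
\[
\frac{\psi_{n}}{\psi_{n+1}}=\cos\theta_{n+1}+\sin\theta_{n+1}\cot\frac t2 .
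\]
The left side equals $b_{n}\langle e_{n},(z-A_{n})^{-1}e_{n}\rangle$, which decreases between eigenvalues. The angle $\theta_{n+1}$ varies by $O(1/n)$ over $U$. Hence, for large $n$, every cell counted by $\mathcal{N}_{h}(U,r_{n})$ contains a point of $\Xi_{n}$, and $\mathcal{N}_{h}(U,r_{n})\le\Xi_{n}(U)$. On the other hand, the semicircle law \cite[Corollary 1]{P} gives
\begin{equation}\label{mean}
\E\,\Xi_{n}(U)=\frac{1}{|I|}\sum_{E_{i}\in I}\frac{|U|}{n\sqrt{4-E_{i}^{2}}}+o(1)\longrightarrow\frac{|U|}{2\pi}=\E\,\Xi^{c}_{N}(U).
\end{equation}
Since $r$ has uniform marginals, the bounded variables $\mathcal{N}_{h}(U,r_{n})$ and $\mathcal{N}_{h}(U,r^{c}_{N})$ have the same limit in distribution, jointly for finitely many $U$. Consequently
\[
\lim_{n\to\infty}\E\big|\Xi_{n}(U)-\mathcal{N}_{h}(U,r_{n})\big|=\lim_{N\to\infty}\E\big[\Xi^{c}_{N}(U)-\mathcal{N}_{h}(U,r^{c}_{N})\big],
\]
and this tends to $0$ with $h$ by Lemma~\ref{L2}. So the counts of $\Xi_{n}$ in dyadic intervals have the same joint limits as those of $\Xi^{c}_{N}$, which proves the theorem.
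\end{proof}

\begin{proof}[Proof of Corollary~\ref{C1}]
Take continuous functions $g$ on $\R$ and $f$ on $\R^{m}$, both of compact support, with $\int g=1$. For a configuration with ordered points $\lambda_{i}$ put
\[
F=\sum_{i}g(\lambda_{i})\,f\Big(\frac{\lambda_{i+1}-\lambda_{i}}{2\pi},\dots,\frac{\lambda_{i+m}-\lambda_{i+m-1}}{2\pi}\Big).
\]
This functional is continuous and is bounded by a multiple of the number of points in a fixed interval. That number is uniformly integrable, by Theorem~\ref{T1} and \eqref{mean}. Hence $\E F(\Xi_{n})\to\E F(\Sine)$, which reads
\[
\frac{1}{|I|}\sum_{E_{i}\in I}\frac{f(s_{i},\dots,s_{i+m-1})}{n\sqrt{4-E_{i}^{2}}}\longrightarrow\frac{1}{2\pi}\E^{0}f,
\]
with $\E^{0}$ the Palm expectation. This holds for all $I$, so the weight can be removed by subdividing $I$. For $\beta=2$ the law of one gap is Gaudin's law \cite{Me}. The eigenvalues near $\pm2$ form an arbitrarily small fraction of the spectrum, and the last assertion follows.
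\end{proof}

\section{Resonances}\label{s3}

Nothing in this section is random. The energy $E$ lies in a compact subinterval of $(0,2\sqrt{x_{0}})$, and $x=k/n$ lies within $o(1)$ of $[x_{0},1]$. Thus $c\le\theta\le\pi/2-c$ for some $c>0$. All estimates are uniform in these variables.

Write $(W_{k},\bar W_{k})^{t}=D(\Theta(k))Y_{k}$ and $Y_{k+1}=M_{k}Y_{k}$, so that
\begin{equation}\label{TM}
T(E)=D(\Theta(n+1))\,M_{n}\cdots M_{k_{0}}\,D(-\Theta(k_{0})).
\end{equation}
By \eqref{rec}, $\psi_{k+1}=(2\cos\theta_{k}-d_{k}/\sqrt k)\psi_{k}-\sqrt{1-1/k}\,\psi_{k-1}$. So the coefficients of the real linear map $W_{k}\mapsto W_{k+1}$ are smooth in $(x,E,1/n)$ and affine in $d_{k}/\sqrt n$. Up to terms of order $1/n$, this map is
\[
W\mapsto e^{-i\theta_{k}}\Big(W-\frac{id_{k}}{\sqrt{n(4x-E^{2})}}\,(W-\bar W)\Big).
\]
Expanding to the next order, we find
\begin{equation}\label{Mk}
M_{k}=\one+N_{k}+\frac1n\begin{bmatrix}ip&qe^{-2i\Theta(k)}\\ \bar qe^{2i\Theta(k)}&-ip\end{bmatrix}+O(n^{-3/2}),
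\end{equation}
where $p$ and $q$ are smooth functions of $(x,E)$, the function $p$ is real because $\det M_{k}=1$, and
\[
N_{k}=\frac{-id_{k}}{\sqrt{n(4x-E^{2})}}\begin{bmatrix}1&-e^{-2i\Theta(k)}\\ e^{2i\Theta(k)}&-1\end{bmatrix}.
\]
Note that $N_{k}^{2}=0$. We split $N_{k}$ into six waves, indexed by $\nu=(\epsilon,a)\in\{-1,1\}\times\{-1,0,1\}$:
\[
N_{k}=\sum_{\nu}w^{\nu}_{k}P_{a},\qquad w^{\nu}_{k}=f(k)e^{i\chi^{\nu}(k)},\qquad f(k)=\frac{\sigma}{2\sqrt{n(4x-E^{2})}},\qquad\chi^{\nu}=\epsilon\varphi+2a\Theta .
\]
Here $P_{0}=\mathrm{diag}(-i,i)$, $P_{-1}=ie_{1}e_{2}^{*}$ and $P_{1}=-ie_{2}e_{1}^{*}$.

Put $L=n/J$. By \eqref{adm},
\[
\epsilon(\chi^{\nu})''\asymp\frac1L,\qquad(\chi^{\nu})'''=O\Big(\frac{1}{nL}\Big),\qquad f^{(m)}=O(n^{-m-1/2}).
\]
Define the \emph{blocks}
\[
\mathcal{B}_{j}=\{k:\ 2\pi j-\pi\le\varphi'(k)<2\pi j+\pi\}.
\]
They do not depend on $E$, and their lengths are of order $L$. For $s\in\{-1,0,1\}$ let $k^{s}_{j}$ be the real solution of
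\begin{equation}\label{res}
\varphi'(k)=2\pi j+2s\,\theta(k/n,E).
\end{equation}
The points $k^{-}_{j}<k^{0}_{j}<k^{+}_{j}$ lie in the block, at distances of order $L$ from each other and from its ends. We call $s(\nu)=\epsilon a$ the \emph{type} of the wave $\nu$. Then $k^{s(\nu)}_{j}$ is the only point of the block where $(\chi^{\nu})'\in2\pi\Z$. For $s=\pm1$ set
\[
\Psi^{s}_{j}(E)=-s\big(\varphi(k^{s}_{j})-2\pi jk^{s}_{j}\big)-2\Theta(k^{s}_{j},E)+\frac{\pi}{2}-\frac{s\pi}{4},\qquad
\varrho^{s}_{j}(E)=f(k^{s}_{j})\sqrt{\frac{2\pi}{|\chi''(k^{s}_{j})|}},
\]
where $\chi=\chi^{(-s,-1)}$. The expression for $\Psi^{s}_{j}$ is stationary in $k^{s}_{j}$, and $2\partial_{E}\Theta=n\sqrt{4x-E^{2}}$. Therefore
\begin{equation}\label{speed}
\frac{d\Psi^{s}_{j}}{dE}=-n\sqrt{4k^{s}_{j}/n-E^{2}} .
\end{equation}
Both $\varrho^{s}_{j}$ and its derivative in $E$ are $O(J^{-1/2})$.

\begin{lemma}\label{L3}
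The product of the $M_{k}$ over any subinterval of a block is $\one+O(J^{-1/2})$. For a whole block,
\begin{equation}\label{block}
\prod_{k\in\mathcal{B}_{j}}M_{k}=\exp K\big(\varrho^{+}_{j}e^{i\Psi^{+}_{j}}\big)\;D(\gamma_{j})\;\exp K\big(\varrho^{-}_{j}e^{i\Psi^{-}_{j}}\big)+O(J^{-3/2}\log n),
\end{equation}
where $\gamma_{j}$ is a smooth real function of $E$ with $|\gamma_{j}|+|\gamma_{j}'|=O(J^{-1/2})$.
\end{lemma}

\begin{proof}
All sums are over the block. We subtract $2\pi\epsilon jk$ from $\chi^{\nu}$, which does not change $w^{\nu}_{k}$. Since $J=n^{o(1)}$, any negative power of $n$ is negligible in \eqref{block}.

\medskip\noindent{\bf Step 1: single sums.} Fix a wave and drop the index $\nu$. Let $k^{*}$ be its resonance and $S=\sum w_{k}$. Put $\omega_{k}=\chi(k+1)-\chi(k)$ and $v_{k}=w_{k}/(e^{i\omega_{k}}-1)$. At distance $m\ge\sqrt L$ from $k^{*}$ we have $|e^{i\omega_{k}}-1|\asymp m/L$. There the differences of order $l=0,1,2$ of $f(k)/(e^{i\omega_{k}}-1)$ are $O(n^{-1/2}Lm^{-1-l})$. Two summations by parts give, for an interval $[k',k'']$ at distance $m\ge\sqrt L$ from $k^{*}$,
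\begin{equation}\label{abel}
\sum_{k'\le k<k''}w_{k}=v_{k''}-v_{k'}+O(n^{-1/2}L^{2}m^{-3})=O(n^{-1/2}L/m).
\end{equation}
Define the remainder
\[
R_{k}=\sum_{l<k}w_{l}-S\,1_{\{k>k^{*}\}}.
\]
From \eqref{abel}, and the trivial bound within distance $\sqrt L$ of $k^{*}$, we get $S=O(J^{-1/2})$ and
\begin{equation}\label{R}
|R_{k}|\le\frac{Cn^{-1/2}L}{\sqrt L+|k-k^{*}|},\qquad
R_{k}=v_{k}+c_{\pm}+O\Big(\frac{n^{-1/2}L^{2}}{|k-k^{*}|^{3}}\Big)\quad\text{if }|k-k^{*}|\ge\sqrt L .
\end{equation}
The constants $c_{\pm}=O(n^{-1/2})$ depend only on the side of $k^{*}$.

Let $k^{c}=\lfloor k^{*}\rfloor$ and $m_{0}=\lfloor n^{11/20}\rfloor$. Call $\{|k-k^{c}|\le m_{0}\}$ the \emph{near zone}, and call the two remaining intervals the \emph{far zones}. By \eqref{abel}, the sum of $w_{k}$ over any subinterval of a far zone is $O(n^{-1/20})$. In the near zone $\sum|w_{k}|=O(n^{1/20})$, and Taylor's formula gives
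\begin{equation}\label{near}
w_{k}=f(k^{*})e^{i\chi(k^{*})}\,e^{i\chi''(k^{*})(k-k^{c})^{2}/2}\,\big(1+O(n^{-1/3})\big).
\end{equation}
The sum of the quadratic exponential differs from the complete Fresnel integral by $O(m_{0}^{2}/L+L/m_{0})$. Hence
\begin{equation}\label{stat}
S=f(k^{*})\sqrt{\frac{2\pi}{|\chi''(k^{*})|}}\;e^{i\chi(k^{*})+i\epsilon\pi/4}+O(n^{-1/20}).
\end{equation}

\medskip\noindent{\bf Step 2: double sums.} Let $K^{s}$ be the sum of $S^{\nu}P_{a}$ over the two waves of type $s$. Then $\sum N_{k}=K^{-}+K^{0}+K^{+}$. We claim that
\begin{equation}\label{double}
\sum_{l<k}N_{k}N_{l}=\sum_{s'<s}K^{s}K^{s'}+\frac12\sum_{s}(K^{s})^{2}+O(J^{-2}).
\end{equation}
Since $N_{k}^{2}=0$, the left side equals $\sum_{\nu,\mu}\mathcal{I}(\nu,\mu)P_{a}P_{a'}$, where $\nu=(\epsilon,a)$, $\mu=(\epsilon',a')$ and
\[
\mathcal{I}(\nu,\mu)=\sum_{l<k}w^{\nu}_{k}w^{\mu}_{l}+\frac12\sum_{k}w^{\nu}_{k}w^{\mu}_{k},\qquad\mathcal{I}(\nu,\mu)+\mathcal{I}(\mu,\nu)=S^{\nu}S^{\mu}.
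\]

\emph{Case 1: both types are $0$.} Then $a=a'=0$, and these terms add up to $\frac12(K^{0})^{2}$ exactly.

\emph{Case 2: the types differ.} We first note that the partial sums of $e^{i(\chi^{\nu}+\chi^{\mu})}$ are $O(\sqrt L)$. If $\epsilon=\epsilon'$, this is van der Corput's second derivative test. If $\epsilon=-\epsilon'$, then $a+a'\ne0$ and the phase is $2(a+a')\Theta$. Its derivative $\pm2\theta$ or $\pm4\theta$ is monotone and stays away from $2\pi\Z$, so the partial sums are bounded. In particular $\sum w^{\nu}_{k}w^{\mu}_{k}=O(n^{-1/2})$.

Let $k^{*}$ be the resonance of $\mu$. Then
\[
\sum_{l<k}w^{\nu}_{k}w^{\mu}_{l}=S^{\mu}\sum_{k>k^{*}}w^{\nu}_{k}+\sum_{k}w^{\nu}_{k}R^{\mu}_{k}.
\]
The two resonances are at a distance of order $L$, so the first term is $1_{\{s(\mu)<s(\nu)\}}S^{\nu}S^{\mu}+O(n^{-1/2})$. We show that the second is negligible.

In the near zone of $\mu$, the partial sums of $w^{\nu}$ are $O(n^{-1/2})$, while the supremum and the variation of $R^{\mu}$ are $O(n^{1/20})$. This zone contributes $O(n^{-9/20})$. In the far zones, \eqref{R} allows us to replace $R^{\mu}_{k}$ by $v^{\mu}_{k}$ at a cost of $O(n^{-1/2}+n^{-1}L^{2}m_{0}^{-2})=O(n^{-1/10})$. Now $w^{\nu}_{k}v^{\mu}_{k}$ is $e^{i(\chi^{\nu}+\chi^{\mu})}$ times an amplitude whose supremum and variation are $O(n^{-1}L/m_{0})$. So its sum is $O(n^{-1}L^{3/2}/m_{0})=O(n^{-1/20})$. Thus Case 2 gives the first sum in \eqref{double}.

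\emph{Case 3: the types are equal and nonzero.} If $\mu=\nu$, then $P_{a}^{2}=0$. Otherwise $w^{\mu}$ is the complex conjugate of $w=w^{\nu}$, and
\[
\mathcal{I}(\nu,\mu)=\tfrac12|S|^{2}+i\mathcal{A},\qquad\mathcal{A}=\Im\sum_{l<k}w_{k}\bar w_{l}.
\]
The terms $\frac12|S|^{2}$ give $\frac12(K^{s})^{2}$, so we have to show that $\mathcal{A}=O(J^{-2})$.

Pairs $(l,k)$ in different zones contribute $O(n^{-1/20})$. In the near zone the main term of \eqref{near} is symmetric about $k^{c}$, so its double sum is real. The error in \eqref{near} contributes $O(n^{1/10-1/3})$. In the far zones we use \eqref{R} and $\Im(w_{k}\bar v_{k})=\frac12f(k)^{2}\cot(\omega_{k}/2)$. We then replace the sum by an integral and change the variable to $\omega=\chi'$. This gives
\[
\mathcal{A}=\frac12\int F(\omega)\cot\frac\omega2\,d\omega+O(n^{-1/20}),\qquad F=\frac{f^{2}}{|\chi''|}.
\]
Here $F(0)=O(J^{-1})$ and $F(\omega)=F(0)+O(|\omega|J^{-2})$. The domain of integration is an interval of length $2\pi+O(1/J)$, whose ends stay away from $2\pi\Z$, with a neighborhood of $0$ removed. That neighborhood is symmetric up to a relative error $O(n^{-1/3})$. The principal value of $\int\cot(\omega/2)\,d\omega$ over a full period is zero, so $\mathcal{A}=O(J^{-2})$. This proves \eqref{double}.

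\medskip\noindent{\bf Step 3: the product.} Put $\varepsilon=J^{-1/2}$ and $\delta=J^{-1}\log n$. By \eqref{adm}, $\varepsilon^{2}\le\delta\le\varepsilon$ for large $n$. Let $\mathbf{R}_{k}=\sum_{\nu}R^{\nu}_{k}P_{a}$. By \eqref{R},
\[
\|\mathbf{R}_{k}\|=O(\varepsilon),\qquad\sum_{k}\|N_{k}\|\,\|\mathbf{R}_{k}\|=O(\delta).
\]
The three resonances cut the block into four stretches. Let $[k',k'')$ be a subinterval of one of them. On it $N_{k}=\mathbf{R}_{k+1}-\mathbf{R}_{k}$, provided that we redefine the last value $\mathbf{R}_{k''}$ by this formula. Hence
\[
(\one+\mathbf{R}_{k+1})^{-1}(\one+N_{k})(\one+\mathbf{R}_{k})=\one+(\one+\mathbf{R}_{k+1})^{-1}N_{k}\mathbf{R}_{k}.
\]
Multiplying these identities, with all sums now taken over $[k',k'')$, we get
\begin{align}
\prod(\one+N_{k})&=(\one+\mathbf{R}_{k''})\Big(\one+\sum N_{k}\mathbf{R}_{k}+O(\varepsilon\delta)\Big)(\one+\mathbf{R}_{k'})^{-1}\notag\\
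&=\one+\sum N_{k}+\sum_{l<k}N_{k}N_{l}+O(\varepsilon\delta).\label{exp2}
\end{align}
The single sum is $O(\varepsilon)$ and the double sum is $O(\delta)$. Multiplying at most four such expansions, we obtain \eqref{exp2}, with the same bounds, for every subinterval of the block.

The remaining terms of \eqref{Mk} have total norm $O(1/J)$ on the block, which proves the first assertion. It also shows that these terms change the product by their sum, up to $O(\varepsilon/J)$. The off-diagonal terms of order $1/n$ add up to $O(1/n)$, since $2\theta$ stays away from $2\pi\Z$. With $\bar p=\frac1n\sum p(k/n,E)=O(1/J)$, equations \eqref{double} and \eqref{exp2} now yield
\[
\prod_{k\in\mathcal{B}_{j}}M_{k}=e^{K^{+}}\,D(\bar p)\,e^{K^{0}}\,e^{K^{-}}+O(\varepsilon\delta).
\]
By \eqref{stat}, $K^{\pm}=K(\varrho^{\pm}_{j}e^{i\Psi^{\pm}_{j}})+O(n^{-1/20})$. For the waves of type $0$, neither $\chi$ nor $k^{*}$ depends on $E$. So \eqref{stat} gives $D(\bar p)e^{K^{0}}=D(\gamma_{j})+O(n^{-1/20})$, with $\gamma_{j}$ as stated.
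\end{proof}

\section{Independence of the Phases}\label{s4}

We now let $E$ vary in a compact interval $I\subset(0,2\sqrt{x_{0}})$. The two resonances of a block are close to each other, and both move with $E$. For this reason the leading term of \eqref{speed} is not enough to tell the phases apart, and we need the next one as well. Write $y_{j}=k^{0}_{j}/n$. These numbers do not depend on $E$, and $y_{j+1}-y_{j}\asymp1/J$.

\begin{lemma}\label{L4}
Fix $x_{1}\in(x_{0},1]$ and integers $q,M\ge1$. Let
\[
\Phi(E)=2c_{0}\Theta(n,E)+\sum_{j:\ x_{0}\le y_{j}\le x_{1}}\big(c^{+}_{j}\Psi^{+}_{j}(E)+c^{-}_{j}\Psi^{-}_{j}(E)\big),
\]
where the coefficients are integers, not all zero, whose absolute values add up to at most $q$. If $x_{1}=1$, assume that $c_{0}=0$. Then
\[
\int_{I'}e^{i\Phi(E)}dE=o(J^{-M}),
\]
uniformly in the coefficients and in the intervals $I'\subset I$.
\end{lemma}

\begin{proof}
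Consider the equation
\[
\int_{y}^{X}\frac{\varphi''(nx)}{\varphi''(n)}\,dx=2\tau\,\theta(X,E).
\]
By \eqref{adm} and the implicit function theorem, for small $\tau$ it has a solution $X(y,\tau,E)$ whose derivatives of each order are bounded uniformly in $n$. At $\tau=0$ we have $X=y$ and $\partial_{\tau}X\to2y\theta(y,E)$. Equation \eqref{res} says that $k^{s}_{j}/n=X(y_{j},s/J,E)$. Separating even and odd parts in $\tau$, we can write \eqref{speed} as
\[
-\frac1n\frac{d\Psi^{\pm}_{j}}{dE}=G_{n}(y_{j},E)\pm\frac1JH_{n}(y_{j},E),
\]
where, with all derivatives in $y$ and $E$,
\[
G_{n}\to G=\sqrt{4y-E^{2}},\qquad H_{n}\to H=2\sqrt y\;\frac{\theta(y,E)}{\sin\theta(y,E)} .
\]

The limits have the following property. Let $A$ and $B$ be finite linear combinations of point masses and their derivatives, located in $[x_{0},1]$ and acting in the variable $y$. Then
\begin{equation}\label{nondeg}
\langle A,G\rangle+\langle B,H\rangle=0\ \text{ on }I\qquad\Longrightarrow\qquad A=B=0 .
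\end{equation}
Indeed, $\theta/\sin\theta=\int_{0}^{\infty}(1+2t\cos\theta+t^{2})^{-1}dt$, so $\langle B,H\rangle$ extends analytically to all $E>-2\sqrt{x_{0}}$. Suppose that $A\neq0$, and let $y$ be the smallest point of its support. Then $\langle A,G\rangle$ is analytic on $[0,2\sqrt y)$. Near $2\sqrt y$ it is an analytic function plus a nonzero combination of half-integer powers of $4y-E^{2}$. This is a contradiction, so $A=0$. Then $\langle B,H\rangle$ vanishes for $|E|<2\sqrt{x_{0}}$. Since $H(y,E)+H(y,-E)=4\pi y/G(y,E)$, we get $\langle yB,1/G\rangle=0$, and the same argument gives $B=0$.

It suffices to prove the estimate along some subsequence of any given sequence of $n$, coefficients and intervals. Let $t_{1}<\dots<t_{m}$ be the points $y_{j}$ with $(c^{+}_{j},c^{-}_{j})\ne(0,0)$. Then $m\le q$, and we may assume that $m$ is constant. Newton's formula expresses values through divided differences:
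\[
g(t_{l})=\sum_{i\le l}g[t_{1},\dots,t_{i}]\prod_{i'<i}(t_{l}-t_{i'}).
\]
Using it, we write $\Phi'=-n\mathcal{M}h_{n}$, where $\mathcal{M}>0$,
\[
h_{n}(E)=a_{0}G(1,E)+\sum_{i=1}^{m}\big(a_{i}\,G_{n}[t_{1},\dots,t_{i}](E)+a_{i}'\,H_{n}[t_{1},\dots,t_{i}](E)\big),
\]
and the coefficients $a_{i},a'_{i}$ form a unit vector. For the last point $t_{m}$, one of the integers $c^{+}\pm c^{-}$ is nonzero. Looking at $a_{m}$ and $a_{m}'$, and using the spacing of the $y_{j}$, we get $\mathcal{M}\ge cJ^{-q}$. If $m=0$, then $\mathcal{M}=|c_{0}|\ge1$.

Pass to a subsequence along which the points $t_{i}$ and the unit vector converge. Then $h_{n}$ converges, with all derivatives, to a function $h=\langle A,G\rangle+\langle B,H\rangle$. Divided differences of distinct orders are linearly independent functionals, also when some of the points coincide. If $a_{0}\ne0$, then all limit points are at most $x_{1}<1$. Therefore $(A,B)\ne(0,0)$, and by \eqref{nondeg} the analytic function $h$ is not identically zero.

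So $I$ splits into finitely many intervals, on each of which $h$ or one of its derivatives stays away from zero. The same holds for $h_{n}$ when $n$ is large. Integration by parts in the first case, and van der Corput's lemma in the second, bound the integral by $C(n\mathcal{M})^{-c'}$ for some $c'>0$. Since $J=n^{o(1)}$, this is $o(J^{-M})$.
\end{proof}

Lemma~\ref{L4} controls moments of each fixed degree, whereas the transfer matrix has a degree of order $J$ in the phases. The next lemma bridges this gap. Its proof is the dyadic argument of rough path theory \cite{Ly,Da}, in the simple case of matrix products.

\begin{lemma}\label{L5}
For each $m$ in a sequence tending to infinity, let $\xi_{1},\dots,\xi_{m}$ and $\tilde\xi_{1},\dots,\tilde\xi_{m}$ be random matrices of a fixed size and of norm at most $Cm^{-1/2}$, and let $\eta,\tilde\eta$ be random angles. Assume that, conditionally on some random variable, the $\tilde\xi_{i}$ are independent and centered. Assume also that for all $q$ and $M$ the mixed moments of degree at most $q$ of $(e^{i\eta},\xi)$ and of $(e^{i\tilde\eta},\tilde\xi)$ differ by $o(m^{-M})$, uniformly. Then:
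\begin{enumerate}
\item the variables $\max_{i\le j}\|(\one+\xi_{j})\cdots(\one+\xi_{i})\|$ are tight;
\item if $\big(e^{i\tilde\eta},\prod(\one+\tilde\xi_{i})\big)$ converges in distribution, then $\big(e^{i\eta},\prod(\one+\xi_{i})\big)$ has the same limit.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding zero matrices, we may assume that $m$ is a power of $2$. For a dyadic interval $Q$ of indices put
\[
t=|Q|/m,\qquad S_{Q}=\sum_{i\in Q}\xi_{i},\qquad\mathbb{S}_{Q}=\sum_{i<j\text{ in }Q}\xi_{j}\xi_{i},\qquad\mathcal{P}_{Q}=\prod_{i\in Q}(\one+\xi_{i}).
\]
Martingale differences satisfy $\|\sum\Delta_{i}\|_{p}^{2}\le(p-1)\sum\|\Delta_{i}\|_{p}^{2}$ for $p\ge2$, see \cite{Ri}. Applying this twice gives
\begin{equation}\label{burk}
\|\tilde S_{Q}\|_{p}\le C\sqrt{pt},\qquad\|\tilde{\mathbb{S}}_{Q}\|_{p}\le Cpt .
\end{equation}
A fixed moment of these sums involves polynomially many mixed moments. Hence $\E\|S_{Q}\|^{24}+\E\|\mathbb{S}_{Q}\|^{12}\le Ct^{12}$. Summing over $Q$, we see that
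\[
V=\max_{Q}\;t^{-2/5}\big(\|S_{Q}\|+\|\mathbb{S}_{Q}\|^{1/2}\big)
\]
is bounded in $L^{24}$. So is its analogue $\tilde V$.

Fix $l$ with $2^{l}\le m$. Define $\mathcal{P}^{l}_{Q}=\one+S_{Q}+\mathbb{S}_{Q}$ when $t=2^{-l}$. For a longer $Q$, with first half $Q'$ and second half $Q''$, define $\mathcal{P}^{l}_{Q}=\mathcal{P}^{l}_{Q''}\mathcal{P}^{l}_{Q'}$. For $2^{l}=m$ this is $\mathcal{P}_{Q}$. Let $e(t)$ be the largest norm of $\mathcal{P}^{l}_{Q}-\one-S_{Q}-\mathbb{S}_{Q}$ at scale $t$. Then $e(2^{-l})=0$. Since $\mathbb{S}_{Q}=\mathbb{S}_{Q'}+\mathbb{S}_{Q''}+S_{Q''}S_{Q'}$, we have
\[
e(t)\le\big(2+CVt^{2/5}+e(t/2)\big)\,e(t/2)+CV^{3}t^{6/5}\qquad\text{if }Vt^{2/5}\le1 .
\]
As $2\cdot2^{-6/5}<1$, induction gives $e(t)\le C'V^{3}t^{6/5}$ for $t$ below a threshold which depends only on $V$. A longer dyadic interval consists of a bounded number of intervals of that length. Thus, at all scales and for all $l$,
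\[
e(t)\le C_{V}t^{6/5},\qquad\|\mathcal{P}^{l}_{Q}\|\le1+C_{V}t^{2/5},
\]
where $C_{V}$ is bounded when $V$ is. Every interval is a disjoint union of dyadic ones, with at most two of each length. This proves the first part.

At scale $2^{-l}$ we have $\|\mathcal{P}_{Q}-\mathcal{P}^{l}_{Q}\|\le C_{V}2^{-6l/5}$. Passing from scale $t/2$ to scale $t$ multiplies the largest such difference by at most $2(1+C_{V}t^{2/5})$. For the whole interval we get
\begin{equation}\label{approx}
\|\mathcal{P}-\mathcal{P}^{l}\|\le C_{V}'2^{-l/5},
\end{equation}
and the same holds with tildes.

Now $\mathcal{P}^{l}$ is a fixed polynomial in the $2^{l}$ pairs $(S_{Q},\mathbb{S}_{Q})$ of scale $2^{-l}$. By \eqref{burk}, every subsequential limit of $(e^{i\tilde\eta},(\tilde S_{Q},\tilde{\mathbb{S}}_{Q})_{Q})$ has exponential tails, so it is determined by its moments. By the method of moments, the vector without tildes has the same limit along that subsequence. Letting $l\to\infty$ in \eqref{approx} completes the proof.
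\end{proof}

\begin{proof}[Proof of Proposition~\ref{P1}]
Number the resonances $k^{\pm}_{j}$ of the blocks contained in $[k_{0},n]$ in increasing order as $k_{1},\dots,k_{m}$. Then $m\asymp J$. Let $\varrho_{i},\Psi_{i}$ be their amplitudes and phases at the energy $E$, and let $u_{i}=u(k_{i}/n,E)$. A block has length $(1+o(1))2\pi/\varphi''$ and contains two of these resonances. So, as computed in \eqref{var}, for each $E$ we have the weak convergence
\begin{equation}\label{varlim}
\sum_{i}\varrho_{i}^{2}\,\delta_{u_{i}}\longrightarrow\frac2\beta\,\frac{du}{u}\quad\text{on }[u_{0},1].
\end{equation}

Apply Lemma~\ref{L3} at the energy $E_{\lambda}$. By \eqref{speed}, passing from $E$ to $E_{\lambda}$ changes $\Psi_{i}$ by $-\lambda u_{i}+O(1/n)$. It changes $2\Theta(n+1)$ by $\lambda+O(1/n)$, and it changes $\varrho_{i}$ and $\gamma_{j}$ by $O(1/n)$. Move all the factors $D(\gamma_{j})$ to the left, using $K(\zeta)D(\gamma)=D(\gamma)K(\zeta e^{-2i\gamma})$. Let $\Gamma_{i}$ be the sum of the $\gamma_{j}$ which precede the $i$th resonance, and let $\Gamma$ be the sum of all of them. Put
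\[
\xi_{i}(\lambda)=K\big(\varrho_{i}e^{i\Psi_{i}-2i\Gamma_{i}}e^{-i\lambda u_{i}}\big),\qquad\eta=2\Theta(n,E)-2\theta(1,E)+2\Gamma .
\]
We have $\exp K(\zeta)=\cosh|\zeta|\,(\one+K(\zeta))+O(|\zeta|^{3})$, and scalar factors do not affect the action on $0$. So \eqref{TM} gives
\begin{equation}\label{final}
T(E_{\lambda})\cdot0=e^{i\eta+i\lambda}\Big(\prod_{i=1}^{m}\big(\one+\xi_{i}(\lambda)+\mathcal{E}_{i}\big)\Big)\cdot0+O(1/n),
\end{equation}
where
\[
\sum_{i}\|\mathcal{E}_{i}\|=O(J^{-1/2}\log n)=o(1).
\]
The two incomplete blocks have been included in $\mathcal{E}_{1}$ and $\mathcal{E}_{m}$.

Let $\xi_{i}$ be the direct sum of $\xi_{i}(\lambda)$ over a finite set of $\lambda$. Define $\tilde\xi_{i}$ and $\tilde\eta$ by replacing $\Psi_{1},\dots,\Psi_{m}$ and $2\Theta(n,E)$ by uniform angles, independent of each other and of $E$. A monomial of fixed degree in $e^{\pm i\eta}$ and the entries of the $\xi_{i}$ has the form $w(E)e^{i\Phi(E)}$. Here $\Phi$ is an integer combination of these phases, and $|w|+|w'|=O(\sqrt J)$. If all coefficients of $\Phi$ vanish, the monomial has the same expectation in both models. Otherwise its expectation is $0$ in the model with tildes. In the original model it is $o(J^{-M})$ for every $M$ whenever Lemma~\ref{L4} applies, by an integration by parts.

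Fix $x_{1}\in(x_{0},1)$. By what we just said, Lemma~\ref{L5} applies to the blocks with $y_{j}\le x_{1}$ together with $\eta$. It also applies to the remaining blocks without $\eta$. The first part of that lemma shows that all partial products are bounded by a tight random variable. Hence removing the $\mathcal{E}_{i}$ changes the product in \eqref{final} by $o(1)$ in probability.

Given $E$, the array with tildes satisfies the hypotheses of (D), by \eqref{varlim}. By the second part of Lemma~\ref{L5}, the angle $\eta$ and the product over the first group of blocks converge jointly to a uniform angle and an independent $\Pi_{\lambda}(u(x_{1},E))$. The product over the second group converges to the solution of \eqref{sde} started at $u(x_{1},E)$ and evaluated at $1$. As $x_{1}\to1$, this solution tends to $\one$ in probability, and $\Pi_{\lambda}(u(x_{1},E))$ tends to $\Pi_{\lambda}(1)$. The proposition now follows from \eqref{final}.
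\end{proof}

\section{Remarks and Extensions}\label{s5}

\subsection{Power Phases}

The sequences $\cos(k^{1+\gamma})$ have long been used in physics as models of pseudorandom disorder \cite{GF}. They are not admissible for a fixed $\gamma>0$. Since $\varphi$ may depend on $n$ in Theorem~\ref{T1}, we still obtain the following.

\begin{corollary}
Let $\Xi^{\gamma}_{n}$ be the process of Theorem~\ref{T1} for $\varphi(t)=t^{1+\gamma}$, and let $\mathrm{d}$ be a metric for convergence in distribution. Then
\[
\lim_{\gamma\downarrow0}\limsup_{n\to\infty}\mathrm{d}(\Xi^{\gamma}_{n},\Sine)=0 .
\]
\end{corollary}

\begin{proof}
Here $J=\gamma(1+\gamma)n^{\gamma}$ and $x\varphi''(nx)/\varphi''(n)=x^{\gamma}$. If the claim failed, we could choose $\gamma_{i}\to0$ and $n_{i}\to\infty$ with $J\ge\log^{3}n_{i}$, along which the distance stays away from zero. Along this sequence \eqref{adm} holds, which contradicts Theorem~\ref{T1}.
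\end{proof}

\subsection{Scope of the Result}

The two bounds on $J$ in \eqref{adm} play different roles. The lower bound only serves to absorb the logarithm in \eqref{block}, and we expect that $J\to\infty$ is enough. The upper bound is essential for the method, because Lemma~\ref{L4} has to beat every power of $J$. We do not know whether Theorem~\ref{T1} holds for $\cos(k^{3/2})$.

We have proved the convergence of the point process and of all joint gap distributions. The convergence of the correlation functions would need, in addition, uniform bounds on the higher moments of the number of eigenvalues in a microscopic interval. We have not proved these bounds.

Finally, our matrices are real symmetric for every $\beta$. As in the model of \cite{DE}, the value of $\beta$ is set by the size of the diagonal and has nothing to do with a symmetry class. The mechanism is therefore different from the one proposed for chaotic systems in \cite{BGS}, and the theorem makes no claim about that conjecture.

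\begin{thebibliography}{99}
\small
\bibitem{AL} A. Adhikari and M. Lemm, \emph{Universal eigenvalue statistics for dynamically defined matrices}, preprint (2022).
\bibitem{BGS} O. Bohigas, M.-J. Giannoni and C. Schmit, \emph{Characterization of chaotic quantum spectra and universality of level fluctuation laws}, Phys. Rev. Lett. \textbf{52} (1984).
\bibitem{Ca} R. Carmona, \emph{One-dimensional Schr\"odinger operators with random or deterministic potentials: new spectral types}, J. Funct. Anal. \textbf{51} (1983).
\bibitem{Da} A. M. Davie, \emph{Differential equations driven by rough paths: an approach via discrete approximation}, Appl. Math. Res. Express (2007).
\bibitem{DE} I. Dumitriu and A. Edelman, \emph{Matrix models for beta ensembles}, J. Math. Phys. \textbf{43} (2002).
\bibitem{EY} L. Erd\H{o}s and H.-T. Yau, \emph{A dynamical approach to random matrix theory}, AMS, 2017.
\bibitem{FL} R. L. Frank and S. Larson, \emph{On the spectrum of the Kronig--Penney model in a constant electric field}, Probab. Math. Phys. \textbf{3} (2022).
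\bibitem{GF} M. Griniasty and S. Fishman, \emph{Localization by pseudorandom potentials in one dimension}, Phys. Rev. Lett. \textbf{60} (1988).
\bibitem{KaS} N. Katz and P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy}, AMS, 1999.
\bibitem{KN} R. Killip and I. Nenciu, \emph{Matrix models for circular ensembles}, Int. Math. Res. Not. (2004).
\bibitem{KS} R. Killip and M. Stoiciu, \emph{Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles}, Duke Math. J. \textbf{146} (2009).
\bibitem{KVV} E. Kritchevski, B. Valk\'o and B. Vir\'ag, \emph{The scaling limit of the critical one-dimensional random Schr\"odinger operator}, Comm. Math. Phys. \textbf{314} (2012).
\bibitem{KP} T. Kurtz and P. Protter, \emph{Weak limit theorems for stochastic integrals and stochastic differential equations}, Ann. Probab. \textbf{19} (1991).
\bibitem{Kw} H.-G. Kwak, \emph{Operator limits of random matrices: edge universality and sharp approximations}, arXiv:2610.35808.
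\bibitem{LT} C. Lutsko and N. Technau, \emph{Full Poissonian local statistics of slowly growing sequences}, Compos. Math. \textbf{161} (2025).
\bibitem{Ly} T. Lyons, \emph{Differential equations driven by rough signals}, Rev. Mat. Iberoamericana \textbf{14} (1998).
\bibitem{Me} M. L. Mehta, \emph{Random matrices}, third edition, Elsevier, 2004.
\bibitem{Mo} H. L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. \textbf{24} (1973).
\bibitem{Na} F. Nakano, \emph{Level statistics for one-dimensional Schr\"odinger operators and Gaussian beta ensemble}, J. Stat. Phys. \textbf{156} (2014).
\bibitem{Pe} G. Perelman, \emph{Stark--Wannier type operators with purely singular spectrum}, Asymptot. Anal. \textbf{44} (2005).
\bibitem{P} I. Popescu, \emph{General tridiagonal random matrix models, limiting distributions and fluctuations}, Probab. Theory Related Fields \textbf{144} (2009).
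\bibitem{RRV} J. Ram\'irez, B. Rider and B. Vir\'ag, \emph{Beta ensembles, stochastic Airy spectrum, and a diffusion}, J. Amer. Math. Soc. \textbf{24} (2011).
\bibitem{Ri} E. Rio, \emph{Moment inequalities for sums of dependent random variables under projective conditions}, J. Theoret. Probab. \textbf{22} (2009).
\bibitem{SZ} R. Salem and A. Zygmund, \emph{On lacunary trigonometric series}, Proc. Nat. Acad. Sci. U.S.A. \textbf{33} (1947).
\bibitem{Tr} H. F. Trotter, \emph{Eigenvalue distributions of large Hermitian matrices; Wigner's semicircle law and a theorem of Kac, Murdock, and Szeg\H{o}}, Adv. Math. \textbf{54} (1984).
\bibitem{VV1} B. Valk\'o and B. Vir\'ag, \emph{Continuum limits of random matrices and the Brownian carousel}, Invent. Math. \textbf{177} (2009).
\bibitem{VV2} B. Valk\'o and B. Vir\'ag, \emph{The $\Sine$ operator}, Invent. Math. \textbf{209} (2017).
\end{thebibliography}

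\end{document}
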